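\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\tO}{\widetilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}

\begin{document}

\title{A sparsified Interior Point Method for exact Optimal Transport in near-quadratic time and near-linear memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
This paper shows that the Optimal Transport (OT) problem on any directed graph with $n$ vertices and integer data bounded by $U$ can be solved exactly in $n^2\,\mathrm{polylog}(nU)$ time with only $n\,\mathrm{polylog}(nU)$ words of working memory. For a dense cost matrix both bounds are optimal up to the polylogarithmic factors. Earlier algorithms with this running time use quadratic memory, and earlier exact algorithms with near-linear memory need time $n^{5/2}$ or more. The method is a regularized interior point method that holds a sparse subset of the arcs. An entropy argument controls the size of this subset and also certifies which adjacency lists need not be read again. As a result, the graph is accessed through only $n\,\mathrm{polylog}(nU)$ single-vertex pricing queries.
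\end{abstract}

\section{Introduction}

Optimal Transport (OT) asks for the cheapest way to turn one distribution of mass into another. In large applications the costs are rarely stored. They are recomputed on demand from coordinates or from an underlying network, because memory runs out long before time does. The Sinkhorn iteration \cite{Cut} suits this setting, since it needs quadratic time per iteration and linear memory, but it only returns an approximation. Exact solvers with a small memory footprint have therefore been sought both among Interior Point Methods (IPMs) \cite{ZG} and among simplex methods \cite{deblais}.

The formulation used here is the one on graphs \cite{CGZ,ES}. Let $G=(V,E)$ be a directed graph on $n$ vertices without loops or parallel arcs. Let $A$ be its incidence matrix, with $-1$ at the tail and $+1$ at the head of each arc. The costs $c_e\in\{1,\dots,U\}$ and the loads $b_v\in\{-U,\dots,U\}$, with $\sum_v b_v=0$, define the primal-dual pair
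\begin{equation}\label{eq:OT}
\min\{\bc^T\bx:\ A\bx=\bb,\ \bx\ge0\},\qquad
\max\{\bb^T\by:\ \mathbf s(\by):=\bc-A^T\by\ge0\}.
\end{equation}
Classical discrete OT is the case of a complete bipartite graph. The input is read-only, and the arcs at any given vertex can be listed on request.

Some optimal flow is supported on a forest, so almost all arcs are irrelevant to the answer. Cipolla, Gondzio and Zanetti \cite{CGZ} exploit this in a proximal-stabilized IPM by omitting the arcs of small weight from the normal equations. They prove that the inner iteration remains polynomially convergent, and they report large savings, which grow with the density of the graph. Their analysis does not bound the number of retained arcs, and every iteration still stores and visits all of $E$. This raises the question of how far sparsification can go. Can an exact method hold only about $n$ arcs, and still examine each arc only a few times on average?

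Table~\ref{tab} lists the previous bounds for dense instances. The methods with near-optimal time \cite{BLN,CKL} maintain variables and dynamic data structures for all arcs. A combinatorial method with almost-linear time on dense graphs has also appeared recently \cite{HJS}. Among the methods with subquadratic memory, we know of none with time below $n^{5/2}$, even for the assignment problem.

\begin{table}[h]
\centering
\caption{Bounds for $|E|=\Theta(n^2)$, omitting factors $n^{o(1)}$ and $\mathrm{polylog}\,U$.}\label{tab}
\begin{tabular}{lll}
\toprule
Method & Time & Memory\\
\midrule
Shortest paths with scaling \cite{Orl} & $n^3$ & $n$\\
Cost scaling, assignment only \cite{GT} & $n^{5/2}$ & $n$\\
First-order method, additive error $\delta$ \cite{AJJ} & $n^2/\delta$ & $n$\\
Low-space IPM, allows capacities \cite{BSW} & $n^3$ & $n^{3/2}$\\
IPMs with dynamic data structures \cite{BLN,CKL} & $n^2$ & $n^2$\\
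This paper & $n^2$ & $n$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Contribution and organization}

The main result, Theorem~\ref{th:main}, answers the question above: problem \eqref{eq:OT} can be solved exactly in time $\tO(n^2)$ and memory $\tO(n)$, reading only $\tO(n)$ adjacency lists in total. The paper is organized as follows.

\begin{itemize}
\item Section~\ref{sec:frame} describes a restricted problem on $\tO(n)$ arcs, with a proximal term for each of them, and the interior step that improves it. The step is a Dikin-type step in the $\ell_1$ norm along a single cycle, as in \cite{WZ,CKL}.

\item Section~\ref{sec:sparse} introduces the sparsification rule, which is the main new ingredient. Each vertex carries a probability distribution at each scale. An arc is inserted when its slack is small and the distributions of its endpoints are far apart, and the insertion mixes them slightly.

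\item Section~\ref{sec:prop} proves that the rule inserts few arcs, that each insertion is almost free, and that the slack of an omitted arc can be monitored without reading the arc. The first proof uses the entropy potential of the cut-matching game \cite{KKOV}. Revisiting only the part of the graph where the iterate has moved is a principle of robust IPMs \cite{BLN}. Here it is applied with no record of the omitted arcs.

\item Section~\ref{sec:conv} proves convergence and the bounds on time and memory.

\item Section~\ref{sec:appl} applies the result to dense OT, to $p$-Wasserstein distances on sparse graphs, and to query complexity. The closest earlier result on queries is that of Blikstad et al.\ \cite{BBE}. Their cutting-plane method finds a maximum bipartite matching with $\tO(n)$ queries, each of which may search all of $E$. Each of ours searches the arcs of one vertex.
\end{itemize}

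\subsection{Notation}

Vectors are written in bold. The symbol $\tO(\cdot)$ hides factors polynomial in $\log(nU)$, and a word has $O(\log(nU))$ bits. Entropy $H$ is measured in nats. A \emph{pricing query} specifies a vertex $u$ and a vector $\mathbf z\in\mathbb R^V$. It returns an arc $(u,v)$ minimizing $c_{uv}-z_v$, or, in its incoming form, an arc $(v,u)$ minimizing $c_{vu}-z_v$, together with its cost. One reading of an adjacency list answers it in time $O(n)$.

\section{Computational Framework}\label{sec:frame}

\subsection{Proximal-stabilized restricted problem}

We first add a root $r$ with $b_r=0$, and arcs $(v,r)$ and $(r,v)$ of cost $C:=nU$ for every other vertex $v$. From now on $G$ is the enlarged graph, $n$ counts the root, and $\OPT$ is the optimal value on $G$. Routing all loads through $r$ gives a feasible flow of cost at most $C^2$. A path through $r$ costs more than any simple path avoiding it. Hence an optimal flow uses $r$ only if the original problem is infeasible.

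Let $\Lambda$ be the least power of two that is at least $c_0\log_2(nU)$, for a large absolute constant $c_0$, and set
\begin{gather*}
L=32\Lambda,\qquad M=2^{16}\Lambda,\qquad K=16LM,\qquad N=256K\Lambda^2n,\\
\varepsilon=\frac1{64K},\qquad \eta=\frac1{8K},\qquad \theta=\frac1{320M}.
\end{gather*}
Thus $N=O(n\Lambda^4)$. Let $\mu_0$ and $\lambda_0$ be the least powers of two with $\mu_0\ge C^2$ and $\lambda_0\ge3CM$. The parameter $\mu$ will be a power of two in $[1/(8N),\mu_0]$. It defines the \emph{levels} $j=0,\dots,J$, with slack scale and flow scale
\[
\lambda_j=2^{-j}\lambda_0,\qquad \varphi_j=\mu/\lambda_j .
\]
Here $J$ is the least index with $\varphi_J>10N\mu_0$. For $c_0$ large we have $J+1\le\Lambda$ and $\ln(n+N)\le\Lambda$.

\begin{definition}[Restricted problem]
A \emph{column} $a$ is a copy of an arc, with a flow $x_a>0$ and a centre $f_a>0$. An arc may have several columns. The algorithm stores a list of columns whose flows add up to a feasible $\bx$. Its potential and its slack estimates are
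\[
\Phi=\frac{\bc^T\bx}{\mu}+\frac12\sum_a\Big(\frac{x_a}{f_a}-1\Big)^2,\qquad
\hat s_a=\frac{\mu}{f_a}\Big(1-\frac{x_a}{f_a}\Big).
\]
A column is \emph{active} if $f_a\ge\varphi_0$. A vector $\by$ is \emph{centred} if
\begin{equation}\label{eq:centred}
|s_a(\by)-\hat s_a|\le\varepsilon\mu/f_a\qquad\text{for every active column }a.
\end{equation}
\end{definition}

Columns are created with $f_a=x_a$, and inactive columns never change. As soon as $|x_a/f_a-1|\ge1/2$, the column is \emph{recentred} by setting $f_a:=x_a$. This is the proximal update, performed one coordinate at a time, and it lowers $\Phi$ by at least $1/8$.

If a circulation $\boldsymbol\Delta$ on the active columns is added to $\bx$, and $d_a:=\Delta_a/f_a$, then $\Phi$ changes by
\begin{equation}\label{eq:change}
\frac1\mu\sum_a(c_a-\hat s_a)\Delta_a+\frac12\|\bd\|_2^2 .
\end{equation}

\subsection{Interior step}

We use one published algorithm as a black box \cite{BNW}. It takes a directed graph with $m$ arcs and integer weights of absolute value at most $W$. It returns either a negative cycle or the distances from a given source, in expected time $m\cdot\mathrm{polylog}(mW)$. Restarting it whenever it exceeds twice its expected time bounds its memory by the same quantity.

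\begin{lemma}\label{lem:step}
Suppose that there are at most $4N$ columns, all with $|x_a/f_a-1|\le1/2$ and $f_a\le\varphi_J$. In expected time $\tO(n)$ one can find either a centred vector $\by$, or a circulation on the active columns with $\varepsilon/4<\|\bd\|_1\le\varepsilon/2$ that lowers $\Phi$ by at least $\varepsilon\|\bd\|_1/4$.
\end{lemma}

\begin{proof}
Replace each active column by a forward and a backward arc, with weights
\[
\pm(c_a-\hat s_a)+\frac{\varepsilon\mu}{2f_a}.
\]
Round these up to multiples of $\varepsilon\lambda_J/2$, a unit that is at most $\varepsilon\mu/(2f_a)$. In this unit the weights are integers of size $\mathrm{poly}(nU)$. Add a source joined to every vertex by an arc of weight zero, and apply \cite{BNW}.

If distances $\by$ are returned, the two triangle inequalities of each column give \eqref{eq:centred}. Otherwise we obtain a simple cycle that is also negative for the unrounded weights. Send along it a power of two chosen so that $\varepsilon/4<\|\bd\|_1\le\varepsilon/2$. By \eqref{eq:change}, $\Phi$ changes by at most $-\varepsilon\|\bd\|_1/2+\|\bd\|_1^2/2\le-\varepsilon\|\bd\|_1/4$.
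\end{proof}

\section{Sparsification of the constraint matrix}\label{sec:sparse}

A centred vector may violate the dual constraints of arcs that have no column. This section specifies which arcs receive a column, and when the arcs at a vertex must be examined again.

\subsection{Links and rows}

Some columns are created as \emph{links} of a level $j$, with $x_a=f_a=\varphi_j$. A link is \emph{live} until it is first recentred, and \emph{broken} afterwards. A broken link remains in the list of columns.

\begin{definition}[Rows]
Fix a level. An \emph{origin} is a label attached to a vertex. A \emph{trajectory} to $v$ consists of an origin and a walk from its vertex to $v$ along links of this level, used in either direction. The \emph{row} $\pi_v$ is a probability distribution on trajectories to $v$. Rows change through two operations.
\begin{itemize}
\item \emph{Reset} of $v$: create a new origin at $v$, and let $\pi_v$ be the point mass on this origin with the empty walk.
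\item \emph{Mixing} along a new link $a$ with endpoints $u,v$: replace simultaneously
\[
\pi_u\leftarrow(1-\eta)\pi_u+\eta\,(\pi_v\circ a),\qquad
\pi_v\leftarrow(1-\eta)\pi_v+\eta\,(\pi_u\circ a),
\]
where $\circ\,a$ appends $a$ to the walk.
\end{itemize}
We write $p_v$ for the distribution of the origin under $\pi_v$, and $\pi_v(a)$ for the probability that the walk uses $a$. The \emph{overlap} of $u$ and $v$ is
\[
\omega(u,v)=\sum_o\min\{p_u(o),p_v(o)\}=1-\tfrac12\|p_u-p_v\|_1 .
\]
\end{definition}

Each link is mixed exactly once, so it appears at most once in any walk. A row is reset whenever it violates one of the conditions
\begin{equation}\label{eq:row}
\sum_{a\text{ broken}}\pi_v(a)\le\frac1{20},\qquad\sum_a\pi_v(a)\le L .
\end{equation}

The rows are far too large to store. We keep only the chronological list of resets and mixings, which will have length $O(N)$. The next lemma shows that this suffices.

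\begin{lemma}\label{lem:eval}
Suppose that the list has length $O(N)$.
\begin{enumerate}
\item Given numbers $g_a$, the sums $\sum_a\pi_v(a)g_a$ can be computed for all vertices and levels in time $O(N)$.
\item Given $u$, the overlaps $\omega(u,v)$ can be estimated within $1/8$, for all $v$ and all levels, in time $O(N\Lambda)$. The probability of failure is at most $(nU)^{-\kappa}$, for any prescribed constant $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, run through the list with one number $h_v$ per row. A reset sets $h_v=0$. A mixing sets $h_u\leftarrow(1-\eta)h_u+\eta(h_v+g_a)$, and symmetrically for $v$.

A similar pass computes $p_v(o)$ for one origin $o$ and all $v$. The transposed pass, run backwards, computes $p_u(o)$ for one $u$ and all $o$. Now
\[
\omega(u,v)=\mathbb E_{o\sim p_u}\min\{1,\,p_v(o)/p_u(o)\}.
\]
At each level, draw $O(\Lambda)$ origins from $p_u$ and make one forward pass for each. Hoeffding's inequality gives the second claim.
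\end{proof}

We call $u,v$ \emph{close} at a level if the estimate is at least $5/8$, and \emph{far} otherwise. Every estimate uses fresh randomness. Until the proof of Theorem~\ref{th:main} we assume that all estimates are accurate, so that
\begin{equation}\label{eq:test}
\text{close}\ \Rightarrow\ \omega(u,v)\ge\tfrac12,\qquad
\text{far}\ \Rightarrow\ \|p_u-p_v\|_1\ge\tfrac12 .
\end{equation}

\subsection{Scans, insertions and flags}

A \emph{scan} of a vertex $u$ is performed at a centred vector $\by$, when all rows satisfy \eqref{eq:row}. For an arc $e$ at $u$, let $j(e)$ be the smallest level at which its endpoints are far. The arc is \emph{eligible} if
\begin{equation}\label{eq:elig}
j(e)=0\qquad\text{or}\qquad s_e(\by)\le\lambda_{j(e)}/M .
\end{equation}
The threshold in \eqref{eq:elig} depends only on the other endpoint of $e$, and it can be computed without reading $E$. Two pricing queries therefore find an eligible arc or show that there is none.

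An eligible arc $e=(v,w)$ is \emph{inserted} as follows. Create a link of level $j=j(e)$ on $e$ and mix along it. Then return its flow $\varphi_j$ from $w$ to $v$:
\begin{itemize}
\item If $j=0$, create ordinary columns with flow $\varphi_0$ on $(w,r)$ and $(r,v)$, omitting a loop if $v$ or $w$ is the root.
\item If $j\ge1$, find $K$ link-disjoint undirected paths from $w$ to $v$, made of live links of level $j-1$, of minimum total length. Send $\varphi_j/K$ along each.
\end{itemize}

Finally, each row has a \emph{counter}. Whenever flows on existing columns change by $\Delta_a=f_ad_a$, the counter of the row $\pi_v$ grows by $\sum_a\pi_v(a)|d_a|$. A vertex becomes \emph{flagged} when one of its rows changes or one of its counters exceeds $\theta$.

\medskip
\noindent\textbf{Algorithm 1 (inner loop).} The input is $\mu$ and a feasible flow $\bx$.
\begin{enumerate}
\item Cancel cycles, without raising the cost, until the support of $\bx$ is a forest. Discard all old columns and rows, and create one column for each arc of the forest. Reset all rows and flag all vertices.
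\item Recentre every column with $|x_a/f_a-1|\ge1/2$. Then reset every row that violates \eqref{eq:row}.
\item Apply Lemma~\ref{lem:step}. If it gives a circulation, add it to $\bx$ and go to step 2.
\item Otherwise it gives a centred $\by$. If no vertex is flagged, return $(\bx,\by)$ and report \emph{success}.
\item Scan a flagged vertex. If it has an eligible arc, insert one such arc. If not, remove its flag and set its counters to zero.
\item If $N$ links have been inserted, return $\bx$ and report \emph{restart}. Otherwise go to step 2.
\end{enumerate}

\noindent\textbf{Algorithm 2 (outer loop).} Start from $\mu=\mu_0$ and the flow through the root. Call Algorithm 1 repeatedly on the current flow until it reports success. If $4N\mu<1$, stop. Otherwise halve $\mu$ and continue.

\section{Properties of the sparsified problem}\label{sec:prop}

In this section we fix one call of Algorithm 1. At any moment, $I\le N$ is the number of links inserted so far and $D\le I$ is the number of broken links. The number of resets made in step 2 is denoted by $R$.

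The first observation is that no link carries much of the total mass of the rows. A broken link can therefore spoil only a few of them.

\begin{lemma}\label{lem:load}
Every link satisfies $\sum_v\pi_v(a)\le2\eta$ at all times. Moreover,
\[
R\le40\eta D+2\eta I/L\le I .
\]
\end{lemma}

\begin{proof}
The sum equals $2\eta$ when $a$ is mixed. Later mixings preserve it, and resets can only lower it.

Sum the first quantity in \eqref{eq:row} over all rows. This total starts at zero, grows by at most $2\eta$ when a link breaks, and is preserved by mixing. A reset caused by the first condition lowers it by more than $1/20$. There are thus at most $40\eta D$ such resets. The total of the second quantity grows by $2\eta$ per insertion, and a reset caused by the second condition lowers it by more than $L$.
\end{proof}

The next result shows that the rule cannot keep inserting arcs unless many links break. Each broken link, in turn, lowers the potential.

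\begin{theorem}\label{th:entropy}
At all times, $I\le N/2+400\Lambda D$.
\end{theorem}

\begin{proof}
Let $\mathcal H$ be the sum of $H(p_v)$ over all vertices and levels. Initially $\mathcal H=0$. Each level has at most $n+R\le n+N$ origins, so each term is at most $\Lambda$. Hence $\mathcal H\le n\Lambda^2$, and a reset lowers $\mathcal H$ by at most $\Lambda$.

For distributions $p,q$ and $m=(1-\eta)p+\eta q$, Pinsker's inequality gives
\begin{align*}
H(m)-(1-\eta)H(p)-\eta H(q)&=(1-\eta)\,\mathrm{KL}(p\|m)+\eta\,\mathrm{KL}(q\|m)\\
&\ge\tfrac12\eta(1-\eta)\|p-q\|_1^2 .
\end{align*}
Mixing is performed only between far vertices. Adding this inequality for the two new rows and using \eqref{eq:test}, we see that each insertion raises $\mathcal H$ by at least $\eta(1-\eta)/4\ge\eta/5$. Therefore $\eta I/5\le n\Lambda^2+\Lambda R$. By Lemma~\ref{lem:load},
\[
I\le40K\Lambda^2n+200\Lambda D+\frac{10\Lambda}{L}\,I .
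\]
Since $10\Lambda/L\le1/2$ and $80K\Lambda^2n\le N/2$, the claim follows.
\end{proof}

We now check that insertions are well defined and raise the potential very little. The reason is that the endpoints of the arc are close at the previous level, where they are joined by many short paths.

\begin{lemma}\label{lem:insert}
An insertion can be carried out in time $\tO(n)$ and raises $\Phi$ by at most $3/M$. It changes the existing columns by a vector $\bd$ with $\|\bd\|_\infty\le2/K$ and $\|\bd\|_1\le12L$.
\end{lemma}

\begin{proof}
If $j=0$, no existing column changes, and $\Phi$ grows by at most $3C\varphi_0/\mu=3C/\lambda_0\le1/M$.

Let $j\ge1$ and $e=(v,w)$. By the minimality of $j$, we have $\omega(v,w)\ge1/2$ at level $j-1$. By \eqref{eq:row}, discarding the trajectories that contain a broken link removes mass at most $1/20$ from each of the two rows. So there are measures $\pi'_v\le\pi_v$ and $\pi'_w\le\pi_w$, each of mass $1/3$, which use only live links and give every origin the same mass.

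Follow $\pi'_w$ backwards from $w$ to the origins, and then follow $\pi'_v$ to $v$. Multiplied by $3K$, this is a flow of value $K$ from $w$ to $v$. By Lemma~\ref{lem:load}, it puts at most
\[
3K\big(\pi_v(a)+\pi_w(a)\big)\le6K\eta\le1
\]
on each link. By \eqref{eq:row}, its total length is at most $6LK$. By the integrality of minimum cost flows, there are $K$ link-disjoint paths of total length at most $6LK$. They are found by $K$ successive shortest path computations on $O(N)$ links.

Since $\varphi_j=2\varphi_{j-1}$, we have $|d_a|=2/K$ on the links of these paths. Thus $\|\bd\|_1\le12L$ and $\frac12\|\bd\|_2^2\le12L/K$. The new column and the paths form a circulation, so its cost can be evaluated with $\mathbf s(\by)$ in place of $\bc$. The new column has $\hat s=0$ and contributes no quadratic term. As in \eqref{eq:change}, the change of $\Phi$ is
\[
\frac{s_e(\by)}{\lambda_j}+\frac1\mu\sum_a\big(s_a(\by)-\hat s_a\big)\Delta_a+\frac12\|\bd\|_2^2
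\le\frac1M+12L\varepsilon+\frac{12L}K\le\frac3M ,
\]
where the sum runs over the paths and we used \eqref{eq:elig} and \eqref{eq:centred}.
\end{proof}

The last property justifies leaving unflagged vertices unread. It concerns all arcs of $G$, including those that the algorithm has never stored.

\begin{theorem}\label{th:feas}
If Algorithm 1 reports success with the vector $\by$, then $s_e(\by)>0$ for every arc $e$.
\end{theorem}

\begin{proof}
Let $e$ have endpoints $u$ and $v$. Consider the last scan that removed the flag of either of them, and let $\by'$ be the centred vector used in it. At that scan $e$ was not eligible. So $j=j(e)\ge1$, the endpoints were close at level $j-1$, and
\[
s_e(\by')>\lambda_j/M .
\]
Neither endpoint has been flagged since its own flag was last removed. Hence the rows $\pi_u,\pi_v$ of level $j-1$ have not changed since that scan, and their counters are at most $\theta$.

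For a link $a$, let $\tau_a$ be the sum of $|d_a|$ over all changes made after that scan. The counters show that $\sum_a\pi_u(a)\tau_a\le\theta$, and likewise for $v$. Call a trajectory \emph{good} if, at termination, it has no broken link, has at most $20L$ links, and satisfies $\sum\tau_a\le20\theta$ along its walk. By \eqref{eq:row} and Markov's inequality, each of the two rows gives mass at most $3/20$ to trajectories that are not good. Since $\omega(u,v)\ge1/2>6/20$, some origin has a good trajectory to $u$ and a good trajectory to $v$.

Together they form a walk between $u$ and $v$ with at most $40L$ links, all live, along which $\sum\tau_a\le40\theta$. The centre of each of these links has remained $\varphi_{j-1}$. Applying \eqref{eq:centred} to both $\by$ and $\by'$ gives
\[
|s_a(\by)-s_a(\by')|\le\lambda_{j-1}(\tau_a+2\varepsilon).
\]
The change of $y_u-y_v$ is a signed sum of these differences along the walk. Therefore
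\[
|s_e(\by)-s_e(\by')|\le\lambda_{j-1}(40\theta+80L\varepsilon)\le\frac{\lambda_{j-1}}{4M}=\frac{\lambda_j}{2M},
\]
and so $s_e(\by)>0$.
\end{proof}

\section{Convergence and complexity}\label{sec:conv}

We first show that a call of the inner loop is well defined and makes progress whichever way it ends.

\begin{theorem}\label{th:inner}
Suppose that Algorithm 1 is called with $\bc^T\bx\le\OPT+8N\mu$. Then all its operations are well defined, and:
\begin{enumerate}
\item on success, $\by$ is dual feasible and $\bc^T\bx-\bb^T\by\le4N\mu$;
\item on restart, $\bc^T\bx$ has decreased by at least $N\mu/(10^4\Lambda)$;
\item it makes $O(N\Lambda)$ scans and executes step 3 at most $O(N\Lambda^4)$ times.
\end{enumerate}
\end{theorem}

\begin{proof}
Every change of flow preserves $A\bx=\bb$. It starts from $|x_a/f_a-1|<1/2$ and has $\|\bd\|_\infty\le1/4$, so all flows stay positive. There are at most $n+3N\le4N$ columns.

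After step 1 we have $\Phi=\bc^T\bx/\mu$. Only insertions raise $\Phi$, by at most $3N/M\le N$ in total. Throughout the call, therefore,
\begin{equation}\label{eq:range}
\OPT\le\bc^T\bx\le\mu\Phi\le\OPT+9N\mu\le10N\mu_0<\varphi_J .
\end{equation}
All costs are at least one, so every flow and every centre is below $\varphi_J$. This is what Lemma~\ref{lem:step} requires. It also shows that no link of level $J$ is ever inserted, since the first one would contradict \eqref{eq:range}. The rows of level $J$ thus remain distinct point masses, and $j(e)$ always exists.

For the first claim, $\by$ is feasible by Theorem~\ref{th:feas}, and the duality gap equals $\sum_ax_as_a(\by)$. An active column contributes at most $\frac32(\frac12+\varepsilon)\mu\le\mu$, by \eqref{eq:centred}. Feasibility on the root arcs gives $s_a(\by)\le3C\le\lambda_0$. An inactive column has $x_a<\varphi_0$, so it also contributes at most $\mu$.

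For the second claim, $I=N$ and Theorem~\ref{th:entropy} give $D\ge N/(800\Lambda)$. Each broken link lowered $\Phi$ by at least $1/8$. The total change of $\Phi$ is thus at most
\[
\frac{3N}{M}-\frac{N}{6400\Lambda}\le-\frac{N}{10^4\Lambda}.
\]
The claim follows because $\bc^T\bx\le\mu\Phi$, with equality after step 1.

For the third claim, the circulations of step 3 lower $\Phi$ by at most $9N$ in total. By Lemma~\ref{lem:step}, there are at most $144N/\varepsilon^2=O(N\Lambda^4)$ of them, and their norms $\|\bd\|_1$ add up to at most $36N/\varepsilon$. Insertions add at most $12LN$ to this sum. By Lemma~\ref{lem:load}, the increments of all counters add up to at most
\[
2\eta\,(36N/\varepsilon+12LN)=O(N).
\]
Counters therefore raise $O(N/\theta)=O(N\Lambda)$ flags. Step 1 raises $n$ flags, and changes of rows raise at most $2I+R\le3N$. Every scan either inserts a link or removes a flag, so there are $O(N\Lambda)$ scans. Every execution of step 3 is followed by a change of flow, a scan, or termination.
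\end{proof}

\subsection{Near-quadratic time and near-linear memory}

We can now state the main result.

\begin{theorem}\label{th:main}
There is a randomized algorithm that, with probability at least $1-1/n$, returns optimal integral primal and dual solutions of \eqref{eq:OT}, or correctly reports infeasibility. It uses $\tO(n)$ words of memory and accesses the graph only through $O(n\log^7(nU))$ pricing queries. Apart from these queries, it runs in time $\tO(n^2)$. In particular, with read-only adjacency lists its total time is $\tO(n^2)$.
\end{theorem}

\begin{proof}
Run Algorithm 2. The hypothesis of Theorem~\ref{th:inner} holds initially because $C^2\le\mu_0$. It is preserved by a restart, and also by a success followed by the halving of $\mu$. For each $\mu$ there are $O(\Lambda)$ restarts, by the second claim of that theorem, and there are $O(\Lambda)$ values of $\mu$. In total we make $O(N\Lambda^3)=O(n\Lambda^7)$ scans and $O(n\Lambda^{10})$ iterations.

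The list of resets and mixings has length at most $n\Lambda+R+I=O(N)$. By Lemmas~\ref{lem:step}, \ref{lem:eval} and \ref{lem:insert}, an iteration takes time $\tO(n)$, including the updates of the counters and the checks of \eqref{eq:row}. Step 1 is done by adding the columns one at a time to a forest and cancelling the cycle that each one closes, in total time $O(Nn)$. A direction of nonpositive cost always decreases some flow, because costs are positive. The columns, the list, the counters and the subroutines all fit in $\tO(n)$ words.

The bounds above hold up to the first inaccurate estimate. A union bound over $\tO(n)$ scans therefore shows that all estimates are accurate with probability at least $1-1/(2n)$. With the same probability, each call of the algorithm of \cite{BNW} ends after $O(\Lambda)$ attempts. We stop the computation if it exceeds the stated bounds.

At termination, $\bx$ and $\by$ are feasible and $\bc^T\bx-\bb^T\by<1$. Cancel cycles once more. A feasible flow on a forest is integral, and its cost is below $\OPT+1$, so it is optimal. For $t\in[0,1)$, the vector with entries $\lfloor y_v+t\rfloor$ is dual feasible, because $\bc$ is integral. Its objective value is an integer, and the average of this value over $t$ is $\bb^T\by>\OPT-1$. The best of these at most $n+1$ vectors is therefore optimal. If the flow uses the root, we report infeasibility. Otherwise we delete the root.
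\end{proof}

\begin{remark}
Words of $O(\log(nU))$ bits suffice. Each amount of flow sent is a power of two of size at least $\varepsilon\varphi_0/(4n)$, and \eqref{eq:range} bounds all flows from above. So flows and centres are stored exactly. The quantities of Lemma~\ref{lem:eval} result from $O(N)$ averaging operations, and can be computed with error $(nU)^{-\kappa}$ for any constant $\kappa$. A sampled origin has $p_u(o)\ge1/\mathrm{poly}(nU)$ with high probability, so the ratios are accurate too. The estimates that use these quantities leave enough room to absorb such errors.
\end{remark}

\section{Applications}\label{sec:appl}

The first consequence concerns classical discrete OT. Zero costs are allowed there, since adding one to every cost does not change the optimal plans.

\begin{corollary}
Let two integer measures of equal mass be supported on $n$ points in total. Suppose that all masses and costs lie in $\{0,\dots,U\}$ and that each cost can be evaluated on demand. With high probability, an optimal plan and optimal potentials can be computed with $\tO(n^2)$ cost evaluations, $\tO(n^2)$ further time and $\tO(n)$ memory.
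\end{corollary}

Up to polylogarithmic factors, this is the time and memory of one Sinkhorn iteration. Neither bound can be improved by more than such factors. The plan can have $\Omega(n)$ nonzero entries. Moreover, with unit masses and all costs equal, any single entry could be lowered so as to change the optimal value, and detecting this requires $\Omega(n^2)$ evaluations.

On a sparse graph, formulation \eqref{eq:OT} gives the $1$-Wasserstein distance directly. For $p>1$, the usual route to the $p$-Wasserstein distance goes through the full matrix of distances. Theorem~\ref{th:main} makes that matrix unnecessary.

\begin{corollary}
Fix an integer $p\ge1$. Consider a strongly connected graph with arc lengths in $\{1,\dots,U\}$, and two measures of equal mass on its vertices with values in $\{0,\dots,U\}$. With high probability, an optimal plan for the cost $\mathrm{dist}(u,v)^p$ can be computed in time $\tO(n|E|)$, with $\tO(n)$ memory in addition to the graph.
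\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} to the complete bipartite instance, whose costs are at most $(nU)^p+1$ after the shift by one. A pricing query is answered by one run of Dijkstra's algorithm, in time $O(|E|+n\log n)$ and memory $O(n)$.
\end{proof}

The bound on pricing queries is also new for unweighted matching.

\begin{corollary}
With high probability, a maximum matching of a bipartite graph on $n$ vertices can be found with $\tO(n)$ queries of the form ``does the vertex $u$ have a neighbour in the set $S$?''.
\end{corollary}

\begin{proof}
Balance the two sides with isolated vertices. Use unit costs, and loads $-1$ and $+1$ on the two sides. An optimal integral flow on the enlarged graph sends as few units as possible through the root, so its other arcs form a maximum matching. A pricing query asks for the neighbour with the largest $z_v$, and binary search finds it with $O(\log n)$ queries of the stated form.
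\end{proof}

Here $u$ may lie on either side. In the demand query model of Nisan \cite{Nis} it must lie on one fixed side, and the corollary does not settle that case.

\section{Conclusion}

Exact Optimal Transport can be solved with near-optimal time and near-optimal memory at once. A regularized interior method achieves this while storing $\tO(n)$ arcs and reading $\tO(n)$ adjacency lists. The proximal terms make the insertion of an arc almost free. The entropy of the rows bounds the number of insertions, and their overlap certifies the omitted arcs.

The result is asymptotic. The constants and the powers of the logarithm are large, and the method has not been tested numerically. The running time is optimal only for dense instances, because each of the $\tO(n)$ iterations is recomputed from scratch. Whether almost-linear time in $|E|$ and near-linear memory in $n$ can be combined at every density is left open here, as is the extension to arcs with capacities.

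\begin{thebibliography}{99}
\bibitem{AJJ} S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford and K.~Tian, \emph{Semi-streaming bipartite matching in fewer passes and optimal space}, SODA 2022.
\bibitem{BNW} A.~Bernstein, D.~Nanongkai and C.~Wulff-Nilsen, \emph{Negative-weight single-source shortest paths in near-linear time}, FOCS 2022.
\bibitem{BBE} J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay and D.~Nanongkai, \emph{Nearly optimal communication and query complexity of bipartite matching}, FOCS 2022.
\bibitem{BLN} J.~van den Brand, Y.~T.~Lee, D.~Nanongkai, R.~Peng, T.~Saranurak, A.~Sidford, Z.~Song and D.~Wang, \emph{Bipartite matching in nearly-linear time on moderately dense graphs}, FOCS 2020.
\bibitem{BSW} J.~van den Brand, Z.~Song and A.~Weng, \emph{Computing flows in subquadratic space}, arXiv:2605.09547, 2026.
\bibitem{CKL} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg and S.~Sachdeva, \emph{Maximum flow and minimum-cost flow in almost-linear time}, FOCS 2022.
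\bibitem{CGZ} S.~Cipolla, J.~Gondzio and F.~Zanetti, \emph{A regularized interior point method for sparse optimal transport on graphs}, arXiv:2307.05186, 2023.
\bibitem{Cut} M.~Cuturi, \emph{Sinkhorn distances: lightspeed computation of optimal transport}, NIPS 2013.
\bibitem{deblais} \emph{deblais: a network simplex for exact optimal transport in linear memory}, arXiv:2612.10976, 2026.
\bibitem{ES} M.~Essid and J.~Solomon, \emph{Quadratically regularized optimal transport on graphs}, SIAM J. Sci. Comput., 40 (2018).
\bibitem{GT} H.~N.~Gabow and R.~E.~Tarjan, \emph{Faster scaling algorithms for network problems}, SIAM J. Comput., 18 (1989).
\bibitem{HJS} B.~Haeupler, Y.~Jiang and T.~Saranurak, \emph{Combinatorial minimum cost flow in almost-linear time on dense graphs}, arXiv:2610.32556, 2026.
\bibitem{KKOV} R.~Khandekar, S.~Khot, L.~Orecchia and N.~K.~Vishnoi, \emph{On a cut-matching game for the sparsest cut problem}, Tech. Rep. UCB/EECS-2007-177, 2007.
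\bibitem{Nis} N.~Nisan, \emph{The demand query model for bipartite matching}, SODA 2021.
\bibitem{Orl} J.~B.~Orlin, \emph{A faster strongly polynomial minimum cost flow algorithm}, Oper. Res., 41 (1993).
\bibitem{WZ} C.~Wallacher and U.~Zimmermann, \emph{A combinatorial interior point method for network flow problems}, Math. Program., 56 (1992).
\bibitem{ZG} F.~Zanetti and J.~Gondzio, \emph{An interior point--inspired algorithm for linear programs arising in discrete optimal transport}, INFORMS J. Comput., 35 (2023).
\end{thebibliography}

\end{document}
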